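# Meromorphic integrals of the heavy top and gyrostat on a single leaf and on a single energy level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all heavy gyrostats, and in particular all heavy tops, that have an additional meromorphic first integral on one complex symplectic leaf. The area constant is arbitrary, and the moments of inertia need not satisfy the triangle inequalities. For all asymmetric bodies, and for symmetric tops outside an explicit discrete set of inertia ratios, we prove more: apart from the Euler and Lagrange cases, no single complex energy level carries a meromorphic integral.

## 1. Introduction

Let $J=\operatorname{diag}(A^{-1},B^{-1},C^{-1})$ with $A,B,C>0$, and let $L,\Lambda\in\mathbb R^3$. The heavy gyrostat is the system

$$\dot M=M\times(JM+\Lambda)+N\times L,\qquad \dot N=N\times(JM+\Lambda),\qquad (M,N)\in\mathbb C^6. \tag{1}$$

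For $\Lambda=0$ these are the Euler–Poisson equations of the heavy top. On each leaf

$$\mathcal M_\chi=\{\langle N,N\rangle=1,\ \langle M,N\rangle=\chi\},\qquad \chi\in\mathbb C,$$

the system is Hamiltonian, with

$$H=\tfrac12\langle M,JM\rangle+\langle\Lambda,M\rangle+\langle L,N\rangle .$$

The brackets are $\{M_i,M_j\}=-\varepsilon_{ijk}M_k$, $\{M_i,N_j\}=-\varepsilon_{ijk}N_k$ and $\{N_i,N_j\}=0$.

We call (1) *integrable on $\mathcal M_\chi$* if it has a meromorphic first integral $F$ on $\mathcal M_\chi$ with $dF\wedge dH\not\equiv0$. Let $\mathcal X_{\chi,h}$ be the set of regular points of the level $H=h$ in $\mathcal M_\chi$. We say that $\mathcal X_{\chi,h}$ *carries an integral* if there is a meromorphic first integral on this threefold that is not constant on any open set. Nothing is assumed about other values of $\chi$ or $h$.

Up to the numbering of the axes, the known integrable cases are the following.

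* **(E)** Euler–Zhukovsky: $L=0$.
* **(L)** Lagrange: $J$ commutes with the rotations about some axis, and $L$ and $\Lambda$ lie on that axis.
* **(K)** Kovalevskaya–Yehia [Ye]: $A=B=2C$, $L_3=0$, $\Lambda_1=\Lambda_2=0$.
* **(G)** Goryachev–Chaplygin–Sretensky [S]: $A=B=4C$, $L_3=0$, $\Lambda_1=\Lambda_2=0$, and $\chi=0$.

### Previous results

Husson [H] classified the tops with a fourth algebraic integral, and Gavrilov [G] did the same for gyrostats.

The strongest general results on transcendental integrals are due to Ziglin and concern $\Lambda=0$. He proved that an asymmetric top with $L\ne0$ has no additional integral, by splitting separatrices at large energy [Z1]. He then proved that a symmetric top is integrable on $\mathcal M_0$ only in the four classical cases [Z3], and extended this to real integrals [Z4, Z5]. Maciejewski and Przybylska [MP] reproved the symmetric case by differential Galois theory. A recent summary is in [PM].

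The proofs in [Z3, MP] use pendulum motions, which lie in $\mathcal M_0$. So they do not apply to an integral defined only on one leaf with $\chi\neq0$. Both proofs also use the triangle inequality for $A,B,C$, and [MP, §6] asks whether new integrable cases appear without it.

### New results

**Theorem 1.** *Let $A,B,C>0$, $L,\Lambda\in\mathbb R^3$ and $\chi\in\mathbb C$ be arbitrary. System (1) is integrable on $\mathcal M_\chi$ if and only if one of (E), (L), (K), (G) holds.*

*If none of them holds and $J$ is not scalar, there is $h_0$ such that no level $\mathcal X_{\chi,h}$ with $|h|>h_0$ carries an integral. For scalar $J$ the same is true for real $h<-h_0$.*

Put

$$\mathcal E=\Big\{\frac n4:\ n=1,2,\dots\Big\}\cup\Big\{\frac{n^2}{4(n-1)}:\ n=3,4,\dots\Big\}.$$

This set has twelve points in the physical range $(0,2]$ of $C/A$.

**Theorem 2.** *Assume one of the following.*

*(a) $A,B,C$ are distinct, $L\neq0$, and $\Lambda$ is arbitrary.*

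*(b) $A=B$, $C/A\notin\mathcal E$, $(L_1,L_2)\ne(0,0)$, and $\Lambda_1=\Lambda_2=0$.*

*Then for every $\chi\in\mathbb C$ and every $h\in\mathbb C$, the level $\mathcal X_{\chi,h}$ carries no integral.*

Theorem 1 extends the theorem of [Z3, MP] from $\chi=0$ to every leaf, and from tops to gyrostats. It answers the question of [MP] in the negative. Theorem 2 also excludes integrals that exist at just one value of the energy.

Both theorems concern complex meromorphic integrals and do not imply the real statements of [Z1, Z4, Z5]. For non-integrable parameters outside Theorem 2, we do not decide whether a level not covered by Theorem 1 can carry an integral.

### Method

After rescaling, a level looks near infinity like a small perturbation of an explicitly solvable system. Its solutions branch in complex time. This branching was used by Husson [H] and Kozlov [K], but their arguments need integrals that can be expanded in the small parameter. A transcendental integral need not have such an expansion.

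We therefore pass to the limit in the symmetries of the integrals instead of the integrals themselves. Iterating return maps close to the identity gives a real Lie algebra of vector fields, as in work of Nakai [N] and Loray–Rebelo [LR] on foliations. The final obstruction is a crossing of complex separatrices, an idea of Ziglin [Z2]. No earlier non-integrability theorem is used.

## 2. Limit symmetries

Let $U\subset\mathbb C^2$ be a domain. A *sequence on $U$* is a sequence of meromorphic functions $F_n$ on open sets $U_n\subset U$ such that:

* no $F_n$ is constant on an open set;
* each compact subset of $U$ lies in $U_n$ for large $n$.

The $F_n$ need not converge in any sense.

A *symmetry* of $F_n$ is a locally biholomorphic map $\phi$, from an open subset of $U_n$ into $U_n$, with $F_n\circ\phi=F_n$. A locally biholomorphic map from an open set $O\subset U$ into $U$ is a *limit symmetry* if on each open $O'\Subset O$ it is the uniform limit of symmetries $\phi_n$ of $F_n$. Among locally biholomorphic maps, limit symmetries are closed under composition, local inversion and locally uniform limits.

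Let $\mathfrak g$ be the set of holomorphic vector fields $X$ on $U$ whose flow maps $\exp(tX)$ are limit symmetries for all **real** $t$.

Suppose that $\eta_n>0$, $\eta_n\to0$, and

$$\phi_n=\mathrm{id}+\eta_nX+o(\eta_n)\quad\text{locally uniformly on }U. \tag{2}$$

By the convergence of Euler's method, $\phi_n^{\lfloor t/\eta_n\rfloor}\to\exp(tX)$ locally uniformly on the domain of $\exp(tX)$. Hence $X\in\mathfrak g$ if each $\phi_n$ is a symmetry of $F_n$. The same conclusion holds if each $\phi_n$ is a limit symmetry.

Applying this to products and commutators of flows shows that $\mathfrak g$ is a real Lie algebra. It is invariant under every automorphism of $U$ that is a limit symmetry.

A *saddle* of a vector field is a zero with eigenvalues $\pm\kappa$, where $\operatorname{Re}\kappa\neq0$.

**Lemma 1.** *If $X\in\mathfrak g$ has a saddle at $p$, then every $Y\in\mathfrak g$ vanishes at $p$, and $DY(p)$ preserves both eigenlines of $DX(p)$.*

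*Proof.* The map $f=\exp X$ has a hyperbolic fixed point at $p$. Let $W^s,W^u$ be small stable and unstable discs, meeting only at $p$. Take symmetries $f_n\to f$ of $F_n$ near $p$. By the stable manifold theorem, for large $n$ the map $f_n$ has a hyperbolic fixed point $p_n\to p$. Its stable and unstable discs $W^s_n,W^u_n$ converge to $W^s,W^u$ as holomorphic graphs.

On $W_n^s$, the function $F_n$ is either identically $\infty$ or a meromorphic function of one variable invariant under a contraction. So it is constant there. Likewise it is constant on $W_n^u$. Let $Z_n$ be the union of the closures in $U_n$ of the two corresponding level sets. This is an analytic curve containing both discs, and every symmetry of $F_n$ maps germs of $Z_n$ onto germs of $Z_n$. Two facts follow.

(i) The curve $Z_n$ is smooth at each point of $W_n^s\cup W_n^u$ other than $p_n$. Otherwise the forward or backward iterates of that point would be singular points accumulating at $p_n$.

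(ii) Every branch of $Z_n$ at $p_n$ is tangent to an eigenline of $Df_n(p_n)$. Indeed, this matrix permutes the finitely many tangent lines, and its eigenvalues have different moduli.

Fix a small real $s$. Put $\psi=\exp(sY)$ and take symmetries $\psi_n\to\psi$. The disc $\psi(W^u)$ crosses $W^s$ transversally at a point $q$ near $p$. Hence $\psi_n(W_n^u)\subset Z_n$ crosses $W_n^s$ transversally at a point $q_n\to q$. By (i), $q_n=p_n$. By (ii), $\psi_n(W_n^u)$ is tangent to $W_n^u$ there.

In the limit, $\psi(W^u)$ passes through $p$ and is tangent to $W^u$. The same argument applies to $W^s$. Thus $\psi(p)=p$, and $D\psi(p)$ preserves both eigenlines. Differentiating at $s=0$ proves the lemma. ∎

From now on $U=D\times\mathbb C^*$, with $D\subset\mathbb C$ a domain and with coordinates $(I,w)$. On $U$ we use the bracket $\{I,w\}=w$. The Hamiltonian field of a function $V$ is then $X_V=wV_w\partial_I-wV_I\partial_w$, and

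$$\{I^ew^j,\,I^fw^k\}=(ek-jf)\,I^{e+f-1}w^{j+k}. \tag{3}$$

The set $\mathfrak h=\{V: X_V\in\mathfrak g\}$ is a real Lie algebra of holomorphic functions.

**Lemma 2.** *Let $I_0\in D$. No sequence on $U$ has both of the following properties.*

1. *Some map $f(I,w)=(I,\mu(I)w)$, with $\mu(I_0)$ a root of unity and $\mu'(I_0)\ne0$, is a limit symmetry.*
2. *For some $V\in\mathfrak h$, the function $V(I_0,\cdot)$ is a non-constant Laurent polynomial.*

*Proof.* Suppose both hold. Replacing $f$ by a power, we may assume $\mu(I_0)=1$. Put $I=I_0+\eta x/\mu'(I_0)$ with $\eta>0$, and write $\partial_\theta=w\partial_w$. In the coordinates $(x,w)$ we have, locally uniformly on $\mathbb C\times\mathbb C^*$,

$$f=\mathrm{id}+\eta\,x\partial_\theta+O(\eta^2),\qquad \exp(\eta^2X_V)=\mathrm{id}+\eta\,\varphi(w)\partial_x+O(\eta^2).$$

Here $\varphi=\mu'(I_0)\,wV_w(I_0,w)$ is a non-constant Laurent polynomial.

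Let $\eta_j=1/j$. Choose relatively compact open sets $O_j$ exhausting $\mathbb C\times\mathbb C^*$ so slowly that both maps, for $\eta=\eta_j$, are defined near $\overline{O_j}$. Then choose $n_j$ so large that on $O_j$ each map is within $\eta_j^2$ of a symmetry of $F_{n_j}$, in the coordinates $(x,w)$.

In these coordinates the functions $F_{n_j}$ form a sequence on $\mathbb C\times\mathbb C^*$. By (2), its Lie algebra contains

$$X=x\partial_\theta,\qquad Y=\varphi\,\partial_x,\qquad [Y,[Y,X]]=-2\varphi\varphi'\partial_x,$$

where a prime denotes $\partial_\theta$.

The function $\varphi'$ takes all but finitely many values on $\mathbb C^*$, and $\varphi\varphi''$ has finitely many zeros. So there is a point $w_0$ at which $s=\varphi'(w_0)$ is real and $\varphi\varphi''\ne0$. The two fields

$$X\pm\varphi\,(\varphi'-s)\,\partial_x$$

belong to the Lie algebra and vanish at $(0,w_0)$. Their eigenvalues there satisfy $\kappa^2=\pm(\varphi\varphi'')(w_0)$, so at least one of the fields has a saddle. But $Y(0,w_0)\neq0$, which contradicts Lemma 1. ∎

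**Lemma 3.** *Let $D=\mathbb C^*$. Then $\mathfrak h$ cannot contain both a nonzero multiple of $I^{-3}$ and a Laurent polynomial $\sum_j v_jI^{e_j}w^j$ that depends on $w$.*

*Proof.* The time-one map of the Hamiltonian $\kappa I^{-3}$ is $(I,w)\mapsto(I,e^{3\kappa/I^4}w)$. Apply Lemma 2 at a point where $3\kappa/I_0^4=2\pi i$. ∎

## 3. Return maps

Each proof below is by contradiction and has the same setting. We have levels $\mathcal X_{\chi,h_n}$ that carry integrals. After rescaling, they become levels $H_n=E_n$ of Hamiltonian systems that converge to a limit system $K_0$, with $E_n\to E_0$.

In the level $K_0=E_0$ we choose a surface $\Sigma\cong U$ transversal to the flow. It is locally cut out in the level by a holomorphic function on phase space, and its two coordinates are restrictions of holomorphic functions. In these coordinates its symplectic form is a nonzero constant multiple of $dI\wedge dw/w$.

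By the implicit function theorem, the same functions define transversals in the levels $H_n=E_n$, parametrized by open sets $U_n$ that exhaust $U$. An integral is locally the pull-back of its restriction to a transversal. Hence the restrictions $F_n$ of our integrals form a sequence on $U$.

A *circuit* is a family of paths in complex time, depending continuously on the initial point in $\Sigma$, along which the solution of the limit system continues and returns to $\Sigma$. A circuit defines a return map for the limit system. On compact sets it also defines return maps for all nearby systems. The return map of $H_n$ is a symmetry of $F_n$. Therefore **every return map of the limit system is a limit symmetry.**

The next lemma is the Poincaré–Melnikov formula in this setting.

**Lemma 4.** *Suppose that $H_n=K_{\epsilon_n}+\nu_n(W+o(1))$, where:*

* *$K_\epsilon$ and the symplectic leaf depend holomorphically on $\epsilon$, and $\epsilon_n\to0$;*
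* *$0\neq\nu_n\to0$ and $\nu_n/|\nu_n|\to\vartheta$;*
* *$o(1)$ is a linear combination of finitely many fixed holomorphic functions, with coefficients tending to $0$.*

*Let $\gamma$ be a circuit along which the return map of $K_\epsilon$ is the identity, for all small $\epsilon$ and all energies near $E_0$. Suppose that the return time of $K_0$ depends only on the energy. Put*

$$V=\int_\gamma W\,dt,$$

*where the integral is taken along solutions of $K_0$. Then the Hamiltonian field of $\vartheta V$ on $\Sigma$ belongs to $\mathfrak g$. In particular, a nonzero constant multiple of $V$ lies in $\mathfrak h$.*

*Proof.* The return map is holomorphic in $\epsilon$, in the energy, and in the coefficients of the perturbation. It is the identity when these coefficients vanish. So the return map of $H_n$ is $\mathrm{id}+\nu_nZ+o(\nu_n)$, where $Z$ is the derivative at $\nu=0$ of the return map of $K_0+\nu W$ at energy $E_0$.

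Extend a coordinate on $\Sigma$ to a local first integral $\varphi$ of $K_0$. Since the nearby orbits close up along $\gamma$, the function $\varphi$ returns to itself under continuation. Its increment along a perturbed orbit is

$$\nu\int_\gamma\{\varphi,W\}\,dt+O(\nu^2)=\nu\{\varphi,V\}+O(\nu^2).$$

The equality holds because the flow of $\varphi$ commutes with that of $K_0$ and preserves the return time. Both $\varphi$ and $V$ are first integrals of $K_0$, so their bracket can be computed on $\Sigma$. Thus $Z$ is the Hamiltonian field of $V$. Now apply (2) with $\eta_n=|\nu_n|$. ∎

The convergence of $\nu_n/|\nu_n|$ can always be arranged by passing to a subsequence.

## 4. Asymmetric bodies: proof of Theorem 2(a)

Suppose that $\mathcal X_{\chi,h}$ carries an integral. Substitute $M\to M/\epsilon$ and $t\to\epsilon t$, with $\epsilon=1/n$. We obtain the Hamiltonian

$$K_\epsilon+\epsilon^2\langle L,N\rangle,\qquad K_\epsilon=\tfrac12\langle M,JM\rangle+\epsilon\langle\Lambda,M\rangle,$$

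on $\mathcal M_{\epsilon\chi}$ at energy $\epsilon^2h$. The limit system is the Euler top on $\mathcal M_0$ at energy $E_0=0$.

**Step 1: the solutions of $K_\epsilon$ are single-valued.** Let $I$ lie in a compact subset of $\mathbb C^*$, and let $\epsilon$ and $E$ be small. The equations $\langle M,M\rangle=I^2$ and $K_\epsilon=E$ define a smooth intersection of two quadrics in $\mathbb P^3$. Indeed, for $\epsilon=E=0$ the quadrics are simultaneously diagonal, with distinct ratios $0,J_1,J_2,J_3$.

The field $M\times\nabla K_\epsilon$ is dual to a holomorphic differential on this elliptic curve, so $M(t)$ is an elliptic function. The curve has four distinct points at infinity, given by

$$(M_1^2:M_2^2:M_3^2)=(J_2-J_3:J_3-J_1:J_1-J_2).$$

Hence the poles $\tau$ of $M(t)$ are simple, and their residues $R_\tau$ span $\mathbb C^3$. The equation of motion gives $R_\tau\times JR_\tau=-R_\tau$.

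The linear equation for $N$ has a simple pole at $\tau$, with residue $v\mapsto v\times JR_\tau$. This operator is skew and has the eigenvalue $-1$, so its eigenvalues are $-1,0,1$. The local monodromy is therefore unipotent. It also lies in $SO(3,\mathbb C)$ and fixes the non-isotropic solution $M$, so it is diagonalizable. Hence it is trivial.

Thus every solution $N(t)$ is meromorphic on $\mathbb C$. Its poles are at most simple, and its residue at $\tau$ is proportional to $R_\tau$.

**Step 2: the transversal.** Fix a solution $M^*(t)$ of Euler's equation, regular at $t=0$, with $\langle M^*,M^*\rangle=1$ and $\langle M^*,JM^*\rangle=0$. Choose solutions $n^\pm(t)$ of $\dot N=N\times JM^*$ such that

$$M^*\times n^\pm=\pm i\,n^\pm,\qquad \langle n^+,n^-\rangle=\tfrac12 .$$

For $(I,w)\in(\mathbb C^*)^2$, the formulas

$$M=I\,M^*(It),\qquad N=w\,n^+(It)+w^{-1}n^-(It)$$

give solutions of the limit system. Their initial points form our surface $\Sigma$. It is transversal because $\dot M^*(0)$ is nonzero and orthogonal to $M^*(0)$. The Hamiltonian flow of $I=\sqrt{\langle M,M\rangle}$ preserves $\Sigma$ and multiplies $w$ by $e^{-it}$. So the symplectic form on $\Sigma$ is a constant multiple of $dI\wedge dw/w$.

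Write $\operatorname{res}_\tau n^\pm=\rho_\tau^\pm R_\tau$. Comparing the double poles in the identity

$$2(n^+\otimes n^-+n^-\otimes n^+)+M^*\otimes M^*=\mathrm{Id}$$

gives $4\rho_\tau^+\rho_\tau^-=-1$. In particular $\rho_\tau^\pm\ne0$.

Consider the circuit in which $It$ runs from $0$ around $\tau$ and back to $0$. By Step 1, Lemma 4 applies, with return time $0$. Therefore $\mathfrak h$ contains a nonzero constant multiple of

$$V_\tau=\langle L,R_\tau\rangle\,\frac{\rho^+_\tau w+\rho^-_\tau w^{-1}}{I}.$$

Since $L\ne0$ and the residues span $\mathbb C^3$, some $V_\tau$ is nonzero.

**Step 3: two of the $V_\tau$ are linearly independent over $\mathbb C$.** Suppose not. For a period $T$ of $M^*$ we have $n^\pm(t+T)=\mu^{\pm1}n^\pm(t)$ with a constant $\mu$. Comparing a nonzero $V_\tau$ with $V_{\tau+T}$ gives $\mu^2=1$. So $n^\pm$ are elliptic functions for the doubled lattice.

All the $V_\tau$ vanish at a common value $w\in\mathbb C^*$. For this $w$, put $N=wn^++w^{-1}n^-$. Then $\langle L,N\rangle$ is an elliptic function without poles, hence constant.

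Both $N$ and $JM^*$ are orthogonal to $M^*$. Therefore $\dot N=N\times JM^*=\varphi(t)M^*$ for a meromorphic function $\varphi$, and $\varphi\,\langle L,M^*\rangle\equiv0$. Since the residues span $\mathbb C^3$, we have $\langle L,M^*\rangle\not\equiv0$. So $\varphi\equiv0$ and $N$ is a constant unit vector. Then $M^*$ stays in the plane $N^\perp$, which is impossible because its residues span $\mathbb C^3$.

**Step 4.** By (3), $\{w/I,\,1/(wI)\}=2I^{-3}$. So the bracket of two independent $V_\tau$ is a nonzero multiple of $I^{-3}$. This contradicts Lemma 3. ∎

## 5. Symmetric bodies

### 5.1. Coordinates and scalings

Multiplying $H$ by a positive constant and rotating the frame, we may assume

$$J=\operatorname{diag}(1,1,c),\quad c=A/C,\qquad L=(2k,0,\ell),\qquad \Lambda_1+i\Lambda_2=2\lambda,\quad \Lambda_3=\sigma .$$

On the part of $\mathcal M_\chi$ where $N_1+iN_2\neq0$ we use the coordinates

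$$m=M_3,\qquad a=N_1+iN_2,\qquad y=\frac{M_1+iM_2}{a},\qquad z=N_3 .$$

The equations of the leaf give

$$N_1-iN_2=\frac{1-z^2}{a},\qquad M_1-iM_2=\frac{2\chi-2mz-y+yz^2}{a}.$$

The nonzero brackets are $\{a,m\}=-ia$ and $\{y,z\}=-i$. We multiply the bracket by $i$, which only rescales time. The equations become

$$\dot a=aH_m,\qquad \dot m=-aH_a,\qquad \dot y=H_z,\qquad \dot z=-H_y. \tag{4}$$

The substitution

$$(m,a,y,z)\to(\epsilon^{-1}m,\ \epsilon^{-p}a,\ \epsilon^{q-1}y,\ \epsilon^{-q}z),\qquad t\to\epsilon t$$

preserves the form of (4) if $H$ is multiplied by $\epsilon^2$. Fractional powers are defined by a choice of $\log\epsilon$. Write $I=yz$ and $G=m-I$. The new Hamiltonian is

$$\begin{aligned}H_\epsilon={}&\tfrac12G^2+\tfrac{c-1}2m^2+\epsilon\sigma m-\tfrac12\epsilon^{2q}y^2+\epsilon^{1+q}\chi y+\epsilon^{2-q}\ell z\\
&+\epsilon^{2-p}ka+\epsilon^{2+p-2q}\,k\,\frac{\epsilon^{2q}-z^2}{a}\\
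&+\epsilon^{1+q-p}\,\bar\lambda\,ay+\epsilon^{1+p-q}\,\lambda\,\frac{(I-2m)z+2\epsilon^{1+q}\chi-\epsilon^{2q}y}{a}.\end{aligned}\tag{5}$$

For $\epsilon=1$ this is $H$. The level $H=h$ becomes $H_\epsilon=\epsilon^2h$.

### 5.2. The case $c\ne1$, $\lambda=0$, $k\neq0$

Take $p=2$ and put

$$K_\epsilon=\tfrac12G^2+\tfrac{c-1}2m^2+ka+\epsilon\sigma m .$$

By (5), $H_\epsilon=K_\epsilon+\nu(W+o(1))$ with the following choices.

| | $q$ | $\nu$ | $W$ |
|---|---|---|---|
| $\ell\neq0$ | $2/3$ | $\epsilon^{4/3}$ | $\ell z-\frac12y^2$ |
| $\ell=0$ | $1$ | $\epsilon^2$ | $\chi y-\frac12y^2-kz^2/a$ |

**The limit system.** For $K_0$ the function $I$ is conserved. Put $u=cm-I$ and $r^2=2cE-(c-1)I^2$. On the level $K_0=E$ we have

$$ka=\frac{r^2-u^2}{2c},\qquad \dot u=\frac{u^2-r^2}{2},\qquad \dot z=(m-I)z .$$

Let $D$ be a domain of values of $I$ on which a nonvanishing branch of $r$ is chosen. Let $\Sigma=\{u=0\}$, with coordinates $I\in D$ and $w=z\in\mathbb C^*$. On $\Sigma$ both $m$ and $a$ are functions of $I$, so the symplectic form is $dy\wedge dz=dI\wedge dw/w$.

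Write $u=r(1-2s)$. The solution starting on $\Sigma$, where $s=1/2$, is given by

$$dt=\frac{ds}{r\,s(1-s)},\qquad ka=\frac{2r^2}{c}s(1-s),\qquad z=w\,(2s)^\alpha(2-2s)^\beta,\qquad y=\frac Iz,$$

where

$$\alpha=\frac1c\Big(1-\frac{(c-1)I}{r}\Big),\qquad \beta=\frac1c\Big(1+\frac{(c-1)I}{r}\Big).$$

Loops in $\mathbb C\setminus\{0,1\}$ based at $s=1/2$ are circuits. The loop around $s=1$ gives the limit symmetry

$$f(I,w)=(I,e^{2\pi i\beta}w). \tag{6}$$

**The function $V$.** Let $\gamma$ be the Pochhammer loop, that is, the commutator of the loops around $0$ and $1$. For $K_\epsilon$ on any nearby level, $I$ is conserved, the equations for $(m,a)$ involve only $m,a,I$, and the equation for $z$ is linear. So all return maps have the form $(I,w)\mapsto(I,\mu(I)w)$, and return times do not depend on $w$. Along the commutator $\gamma$, the return map is therefore the identity and the return time is $0$. Thus Lemma 4 applies.

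For non-integers $e_0,e_1$, Pochhammer's formula [WW, §12.43] states that, up to a nonzero factor,

$$\int_\gamma s^{e_0-1}(1-s)^{e_1-1}ds=(1-e^{2\pi ie_0})(1-e^{2\pi ie_1})\frac{\Gamma(e_0)\Gamma(e_1)}{\Gamma(e_0+e_1)}.$$

This vanishes exactly when $e_0+e_1\in\{0,-1,-2,\dots\}$. Assume that

$$I\ne0,\qquad 2\alpha\notin\mathbb Z,\qquad 2\beta\notin\mathbb Z. \tag{7}$$

Since $\alpha+\beta=2/c$, the terms of $W$ contribute to $V=\int_\gamma W\,dt$ as follows.

| term | $(e_0,e_1)$ | contributes a multiple of | the multiple is zero exactly when |
|---|---|---|---|
| $z$ | $(\alpha,\beta)$ | $w/r$ | never |
| $z^2/a$ | $(2\alpha-1,2\beta-1)$ | $w^2/r^3$ | $c\in\{2,4\}$ |
| $y$ | $(-\alpha,-\beta)$ | $I/(rw)$ | $2/c\in\mathbb Z$ |
| $y^2$ | $(-2\alpha,-2\beta)$ | $I^2/(rw^2)$ | $4/c\in\mathbb Z$ |

The four powers of $w$ are distinct, so the contributions cannot cancel.

**Large energies.** Assume that neither (K) nor (G) holds, and that levels with $|h_n|\to\infty$ carry integrals. Choose $\epsilon_n$ with $\epsilon_n^2h_n=1$, so that $E_0=1$. Let $D$ be a small disc around $0$.

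Since $c\neq1$, both $\alpha$ and $\beta$ have nonzero derivative at $I=0$. So there is $I_0\in D$ satisfying (7), with $\beta(I_0)\in\mathbb Q$ and $\beta'(I_0)\ne0$. The Laurent polynomial $V(I_0,\cdot)$ contains a nonzero multiple of

* $w$, if $\ell\neq0$;
* $w^2$, if $\ell=0$ and $c\notin\{2,4\}$;
* $w^{-1}$, if $\ell=0$, $c=4$ and $\chi\ne0$.

These are all the possibilities outside (K) and (G). Together with (6), this contradicts Lemma 2. Hence no level with sufficiently large $|h|$ carries an integral.

**Proof of Theorem 2(b).** Let $1/c\notin\mathcal E$, so that in particular $c\neq1$. Suppose that one level $\mathcal X_{\chi,h}$ carries an integral. Take $\epsilon_n=1/n$, so that $E_0=0$. Take $D=\mathbb C^*$ and $r=bI$, where $b=\sqrt{1-c}$, with $b>0$ if $c<1$. The exponents are now constant:

$$\alpha=\frac1{1-b},\qquad\beta=\frac1{1+b}.$$

Put $\mu=e^{2\pi i\beta}$. We claim that (7) holds and that $\mu^j\ne1$ for $1\le j\le4$.

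If $c>1$, then $\alpha$ and $\beta$ are not real. So $|\mu|\ne1$ and the claim holds.

If $c<1$, then $\alpha>1$ and $1/2<\beta<1$. An equality $2\alpha=n\in\mathbb Z$ would give $n\geq3$ and $1/c=n^2/(4(n-1))$, which is excluded. The values $\beta=2/3$ and $\beta=3/4$ correspond to $\alpha=2$ and $\alpha=3/2$, so they are excluded too. This proves the claim.

Since $4/c\notin\mathbb Z$, none of the four multiples in the table vanishes. Hence $\mathfrak h$ contains

$$v_1\frac wI+v_{-2}\frac I{w^2}\quad\text{if }\ell\ne0,\qquad\qquad v_2\frac{w^2}{I^3}+v_{-2}\frac I{w^2}+\frac{v_{-1}}w\quad\text{if }\ell=0,$$

where the $v_j$ are constants and $v_1,v_2,v_{-2}\neq0$.

By (6), $\mathfrak h$ is invariant under the operator $(SV)(I,w)=V(I,\mu w)$. It is therefore invariant under

$$S_j=(S-\mu^j)(S-\bar\mu^j),$$

which is a polynomial in $S$ with real coefficients. The operator $S_j$ kills $w^j$. By the claim, it multiplies $w^{j'}$ by a nonzero number whenever $\{|j|,|j'|\}=\{1,2\}$.

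If $\ell\ne0$, applying $S_{-2}$ and $S_1$ shows that $\mathfrak h$ contains nonzero multiples of $w/I$ and of $I/w^2$. By (3),

$$\{w/I,\{w/I,\,I/w^2\}\}=2I^{-3}.$$

If $\ell=0$, applying $S_{-1}$ gives $P+Q\in\mathfrak h$, where $P$ and $Q$ are nonzero multiples of $w^2/I^3$ and $I/w^2$. Then

$$\{P+Q,\,S(P+Q)\}=(\mu^{-2}-\mu^2)\{P,Q\},\qquad \{w^2/I^3,\,I/w^2\}=4I^{-3}.$$

In both cases $\mathfrak h$ contains a nonzero multiple of $I^{-3}$. This contradicts Lemma 3. ∎

### 5.3. The case $c\neq1$, $\lambda\ne0$, $L\neq0$

Suppose that levels with $|h_n|\to\infty$ carry integrals, and choose $\epsilon_n^2h_n=1$. If $k\ne0$, take $(p,q)=(3/2,1/2)$ and $W=ka$. If $k=0$, take $(p,q)=(5/2,3/2)$ and $W=\ell z$. In both cases (5) gives

$$H_\epsilon=K_0+\epsilon^{1/2}(W+o(1)),\qquad K_0=\tfrac12G^2+\tfrac{c-1}2m^2+\bar\lambda\,ay .$$

For $K_0$, equations (4) give $\dot m=\dot I=-\bar\lambda ay$ and $\dot y=-Gy$. So $G$ is conserved.

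Take $\Sigma=\{m=0\}$, with coordinates $G$ near $0$ and $w=y\in\mathbb C^*$. Here $G$ plays the role of $I$ in §2. The flow of $G$ preserves $\Sigma$ and multiplies $w$ by $e^{-t}$, so the symplectic form is as required.

Put $r^2=(c-1)(2E-G^2)$. The solutions of energy $E$ are

$$m=-\frac r{c-1}\tanh\frac{rt}2,\qquad y=we^{-Gt},\qquad a=-\frac{\dot m}{\bar\lambda y},\qquad z=\frac{m-G}{y}.$$

A path from $0$ to $2\pi i/r$ that avoids the poles gives the limit symmetry

$$(G,w)\mapsto(G,e^{-2\pi iG/r}w).$$

The solutions are single-valued. So Lemma 4 applies, with $K_\epsilon=K_0$, to a closed loop around the pole $t=\pi i/r$. Put

$$\rho=\oint me^{Gt}dt=-\frac{4\pi i}{c-1}e^{\pi iG/r}\neq0.$$

Then $V=kG\rho/(\bar\lambda w)$ if $k\neq0$, and $V=\ell\rho/w$ if $k=0$.

The function $G/r$ has a simple zero at $G=0$. Choose a small $G_0\ne0$ at which its value is rational. Then Lemma 2 gives a contradiction. Hence no level with sufficiently large $|h|$ carries an integral.

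### 5.4. The case $c=1$

If (L) fails, then $L$ and $\Lambda$ are linearly independent. Choose the frame so that $k=0$, $\ell\neq0$ and $\lambda>0$. Suppose that levels with real $h_n\to-\infty$ carry integrals. Choose $\epsilon_n\in i\mathbb R_{>0}$ with $\epsilon_n^2h_n=1/2$.

Take $p=q=2$ and put $w=a/z$. Then $ay=w(m-G)$ and $(I-2m)z/a=-(m+G)/w$. So (5) becomes $H_\epsilon=K_0+\epsilon(W+o(1))$, where

$$K_0=\tfrac12G^2+\ell z,\qquad W=m\,\xi(w)-\lambda G\,(w+w^{-1}),\qquad \xi(w)=\sigma+\lambda(w-w^{-1}).$$

For $K_0$ the functions $m$ and $w$ are conserved, and $\dot G=-\ell z=\frac12G^2-E$. Take $\Sigma=\{G=0\}$, with coordinates $(m,w)\in\mathbb C\times\mathbb C^*$ and bracket $\{w,m\}=w$.

At $E_0=1/2$ we have $dt=2\,dG/(G^2-1)$. The loops around $G=1$ and $G=-1$ have identity return maps, and their return times depend only on the energy. Lemma 4 applies with $K_\epsilon=K_0$ and $\vartheta=i$, and the two loops give

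$$V_\pm=2\pi i\,\big(\pm m\,\xi(w)-\lambda(w+w^{-1})\big).$$

Taking real linear combinations of $iV_+$ and $iV_-$, we find that $\mathfrak g$ contains the Hamiltonian fields of $m\xi$ and of $w+w^{-1}$. These are

$$X=w\xi\,\partial_w-mw\,\frac{d\xi}{dw}\,\partial_m,\qquad Y=-(w-w^{-1})\,\partial_m .$$

The function $\xi$ has a root $w_0>0$. The field $X$ vanishes at $(m,w)=(0,w_0)$, with real nonzero eigenvalues $\pm\lambda(w_0+w_0^{-1})$. So this point is a saddle.

If $w_0\ne1$, then $Y$ does not vanish there. If $w_0=1$, the linear part of $Y$ there is nonzero and nilpotent, so it cannot preserve two distinct lines. Either way Lemma 1 is contradicted. Hence no level with sufficiently negative real $h$ carries an integral.

## 6. Proof of Theorem 1

In the cases (E), (L), (K), (G) polynomial integrals are known; see [Ye] and [S] for the last two. Their parts of highest degree in $M$ are, respectively, multiples of

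$$\langle M,M\rangle,\qquad M_3,\qquad (M_1^2+M_2^2)^2,\qquad M_3(M_1^2+M_2^2).$$

For scalar $J$, we treat (E) as a special case of (L). In each case the leading part is functionally independent of $\langle M,JM\rangle$ on a generic plane $N^\perp$. So the integral is independent of $H$ on the leaf.

Now assume that none of the four cases holds. Then $L\neq0$, and exactly one of the following applies.

* The moments of inertia are distinct. This is §4.
* Exactly two moments are equal and $\lambda=0$. Then $k\ne0$, because (L) fails. This is §5.2.
* Exactly two moments are equal and $\lambda\neq0$. This is §5.3.
* All three moments are equal. This is §5.4.

This proves the assertion about energy levels. In particular, uncountably many levels carry no integral.

Suppose finally that $F$ is a meromorphic first integral on the connected manifold $\mathcal M_\chi$, with $dF\wedge dH\not\equiv0$. The poles of $F$ and the zeros of $dF\wedge dH$ together form a proper analytic subset, which has at most countably many irreducible components. If $F$ is infinite or constant on an open part of $\mathcal X_{\chi,h}$, then $H\equiv h$ on one of these components. Hence $\mathcal X_{\chi,h}$ carries an integral for all but countably many $h$. This is a contradiction. ∎

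## References

[G] L. Gavrilov, Non-integrability of the equations of heavy gyrostat, *Compositio Math.* 82 (1992), 275–291.

[H] É. Husson, Recherche des intégrales algébriques dans le mouvement d'un solide pesant autour d'un point fixe, *Ann. Fac. Sci. Toulouse* (2) 8 (1906), 73–152.

[K] V. V. Kozlov, Nonexistence of single-valued integrals and branching of solutions in rigid body dynamics, *Prikl. Mat. Mekh.* 42 (1978), 400–406.

[LR] F. Loray, J. Rebelo, Minimal, rigid foliations by curves on $\mathbb{CP}^n$, *J. Eur. Math. Soc.* 5 (2003), 147–201.

[MP] A. J. Maciejewski, M. Przybylska, Differential Galois approach to the non-integrability of the heavy top problem, *Ann. Fac. Sci. Toulouse Math.* (6) 14 (2005), 123–160; arXiv:math/0404367.

[N] I. Nakai, Separatrices for non solvable dynamics on $\mathbb C,0$, *Ann. Inst. Fourier* 44 (1994), 569–599.

[PM] M. Przybylska, A. J. Maciejewski, Top on a smooth plane, *Chaos* 34 (2024), 043144; arXiv:2504.17291.

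[S] L. N. Sretensky, On some cases of integration of the equations of motion of a gyrostat, *Dokl. Akad. Nauk SSSR* 149 (1963), 292–294.

[WW] E. T. Whittaker, G. N. Watson, *A Course of Modern Analysis*, 4th ed., Cambridge University Press, 1927.

[Ye] H. M. Yehia, New integrable cases of the gyrostat motion, *Vestnik Moskov. Univ. Ser. 1 Mat. Mekh.* (1987), no. 4, 88–90.

[Z1] S. L. Ziglin, Splitting of separatrices, branching of solutions and nonexistence of an integral in the dynamics of a rigid body, *Trudy Moskov. Mat. Obshch.* 41 (1980), 287–303.

[Z2] S. L. Ziglin, Self-intersection of the complex separatrices and the nonexistence of the integrals in the Hamiltonian systems with one-and-half degrees of freedom, *J. Appl. Math. Mech.* 45 (1981), 411–413.

[Z3] S. L. Ziglin, Branching of solutions and nonexistence of first integrals in Hamiltonian mechanics II, *Funktsional. Anal. i Prilozhen.* 17:1 (1983), 8–23.

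[Z4] S. L. Ziglin, On the absence of a real-analytic first integral in some problems of dynamics, *Funktsional. Anal. i Prilozhen.* 31:1 (1997), 3–11.

[Z5] S. L. Ziglin, On the absence of an additional real-analytic first integral in the problem on the motion of a dynamically symmetric heavy rigid body around a fixed point, *Funktsional. Anal. i Prilozhen.* 58:3 (2024), 89–105.
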